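\documentclass[12pt,oneside]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\E{\mathbb E}
\def\cA{\mathcal A}
\def\cC{\mathcal C}
\def\cE{\mathcal E}
\def\cF{\mathcal F}
\def\cG{\mathcal G}
\def\cL{\mathcal L}
\def\cM{\mathcal M}
\def\cN{\mathcal N}
\def\cP{\mathcal P}
\def\cT{\mathcal T}
\def\cU{\mathcal U}
\def\cZ{\mathcal Z}
\def\e{\varepsilon}
\def\ov{\overline}

\begin{document}

\title[Approach to equilibrium for all ergodic states]
{Approach to equilibrium for all ergodic states of a quantum spin system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the long time behavior of translation invariant states of infinite
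quantum spin systems. In every dimension we construct a translation invariant
interaction with stretched exponential decay under which every translation
ergodic state converges, as $t\to\pm\infty$, to the thermal equilibrium state
with the same energy density. The convergence holds without time averaging,
and no entropy or clustering condition is imposed on the initial state.
The interaction is a limit of conjugates of one Ising interaction.
\end{abstract}

\maketitle

\section{Introduction}

Thermodynamics rests on the observation that a large isolated system settles
into a state determined by a few conserved quantities. The problem of deriving
this from reversible dynamics goes back to Boltzmann. It is known as approach
to equilibrium, or the zeroth law \cite[Appendix I.1]{Si}. For infinite quantum
spin systems it was formulated by Jak\v si\'c, Pillet, and Tauber in \cite{JPT}:
one starts from a translation invariant state and asks whether the limit points
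of its time averages are thermal.

We construct a system for which the states themselves converge, whatever the
initial ergodic state. Let $\cA$ be the $C^*$-algebra of spins $1/2$ on $\Z^d$,
let $\tau_x$ be the translations, and let $\cT$ be the set of translation
invariant states with the weak$^*$ topology. The extreme points of $\cT$ are
called {\em ergodic}. They include all translation invariant product states,
pure or mixed, and all translation invariant states with decaying correlations.
A self-adjoint $h\in\cA$ is the density of the formal Hamiltonian
$\sum_x\tau_xh$. The {\em energy} of $\omega\in\cT$ is $\omega(h)$, and its
{\em entropy} is
$$
  s(\omega)=-\lim_{\Lambda}\,|\Lambda|^{-1}\,
  \mathrm{tr}\,(\omega_\Lambda\log\omega_\Lambda),
$$
where $\omega_\Lambda$ is the density matrix of $\omega$ in a growing cube
$\Lambda$. A state is an {\em equilibrium state} if it maximizes $s$ among the
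states in $\cT$ with the same energy. For non-extreme energies this is the
Gibbs variational principle: the state maximizes $s(\omega)-\beta\omega(h)$
for some $\beta\in\R$.

Convergence in infinite volume was proved for Ising interactions by Emch
\cite{E} and Radin \cite{R}, and for free gases by Lanford and Robinson
\cite{LR2}. These systems have infinitely many conservation laws, and the
limits are in general not thermal. In finite volume, thermalization at most
times was obtained under assumptions on the spectrum and on the initial state
in \cite{MAMW,PC}, and for computational basis states of particular models in
\cite{P}. Kapustin \cite{Ka} proved thermalization for a class of classical
Floquet systems, which have no conserved energy. Jak\v si\'c, Pillet, and
Szczepanek \cite{JPS} gave a conditional criterion, which requires the limit
states to be equilibrium states of some finite range interaction. None of these
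works gives a Hamiltonian for which all ergodic states approach equilibrium,
even in time average.

\vskip.1cm

We write $|x|$ for the maximum norm, $\Lambda_R=\{x\in\Z^d:|x|\le R\}$, and
$\E_R$ for the normalized partial trace over the complement of $\Lambda_R$.

\begin{definition}
Let $\lambda=1/(20d+20)$. We denote by $\cA_\infty$ the Fr\'echet algebra of
those $A\in\cA$ for which
$$
  \|A\|_p=\|A\|+\sup_{R\ge0}\,e^{pR^\lambda}\,\|A-\E_RA\|<\infty
  \quad\text{for all } p\ge1 .
$$
A self-adjoint element of $\cA_\infty$ is called an {\em interaction}.
\end{definition}

Every interaction $h$ generates a group $\alpha^h_t$ of automorphisms of $\cA$,
see Section \ref{dynamics}. We begin with the simpler case of Ising
interactions. We identify the diagonal subalgebra of $\cA$ with $C(X)$, where
$X=\{0,1\}^{\Z^d}$ has coordinates $\xi_x$, and we let $\Delta:\cA\to C(X)$ be
the conditional expectation that erases the off-diagonal entries. Let
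\begin{equation}\label{k}
  k=\xi_0+\tfrac12\sum_{z\ne0}J(z)\,\xi_0\xi_z,\qquad
  J(z)=J(-z)=c_0\,\zeta_z\,e^{-\sqrt{|z|}},\quad \zeta_z\in[1,2],
\end{equation}
where $c_0>0$ is so small that $\sum_zJ(z)\le1/2$ for all choices of $\zeta_z$.

\begin{proposition}\label{Ising}
For almost every choice of the numbers $\zeta_z$ and for every $\omega\in\cT$,
the states $\omega\circ\alpha^k_t$ converge to $\omega\circ\Delta$ as
$t\to\pm\infty$.
\end{proposition}

Here the limit still remembers every diagonal expectation. Our main result
shows that after an arbitrarily small perturbation it remembers only the energy.

\begin{theorem}\label{main}
Let $d\ge1$. Every neighborhood of the external field $\xi_0$ in $\cA_\infty$
contains an interaction $h$ such that
\begin{enumerate}
\item for each $u$ in the interval $\{\omega(h):\omega\in\cT\}$ there is exactly
one equilibrium state $\nu_u$ of energy $u$;
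\item for every ergodic state $\omega$ and every $A\in\cA$,
$$
  \lim_{t\to\pm\infty}\omega(\alpha^h_tA)=\nu_u(A),
  \quad\text{where } u=\omega(h).
$$
\end{enumerate}
\end{theorem}

Ergodicity cannot be dropped, since each ergodic component keeps its own energy.
Integrating (2) over the ergodic decomposition, we obtain the following.

\begin{corollary}
For $h$ as above and every $\omega\in\cT$, the states $\omega\circ\alpha_t^h$
converge to $\int\nu_u\,dm(u)$, where $m$ is the distribution of the energies of
the ergodic components of $\omega$. In particular, every translation invariant
stationary state is a mixture of equilibrium states.
\end{corollary}

The last assertion is the spin system form of the ergodic hypothesis that is
assumed in the derivation of the Euler equations in \cite{NY}.

Our interaction has many-body terms of arbitrarily large diameter, and we obtain
no rate of convergence. We do not know whether the theorem holds for an
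interaction of finite range, or for one with the exponential decay used
in \cite{JPT}.

\vskip.1cm

We use the approximation by conjugation method of Anosov and Katok \cite{AK}.
As in its versions for a prescribed Liouville rotation \cite{FS,Sa}, the model
$k$ is fixed, and convergence comes from comparing the accuracy of its
resonances with explicit bounds on the conjugacies. Each conjugacy slightly
rotates the atypical configurations in a large cube toward typical ones of
almost the same energy. The latter carry markers, as in the coding arguments of
symbolic dynamics \cite{Kr}. By reversibility, some states are rotated in the
wrong direction. The markers detect such states, and we show that for any
$\omega\in\cT$ their weights are summable over the steps of the construction.
This is what allows us to treat {\em all} ergodic states.

\section{Preliminaries}

Throughout the paper, $C$ denotes constants that depend only on $d$.

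\subsection{Dynamics of spin systems}\label{dynamics}
(A general reference is \cite{NSY}.)
For $h,A\in\cA_\infty$ the series $D_hA=i\sum_x[\tau_xh,A]$ converges in
$\cA_\infty$ and defines a continuous bilinear map. The next statement collects
standard consequences of the Lieb--Robinson bounds \cite{LiR,NSY}. For (1) one
uses the weights $e^{-pr^\lambda}(1+r)^{-d-1}$, $p\ge1$.

\begin{theorem}\label{LR}
Let $h$ be an interaction.
\begin{enumerate}
\item The finite volume evolutions converge to a strongly continuous group
$\alpha^h_t$ that commutes with translations. Its generator extends $D_h$.
For bounded $t$ the maps $\alpha^h_t$ preserve $\cA_\infty$ and are
equicontinuous on it.
\item If $h$ is supported in a cube of side $2n$ and $\|h\|\le2$, then for
$|t|\le1$, $R\ge1$, and $A$ supported in $\Lambda_{R/2}$,
$$
  \|\alpha^h_tA-\E_R\,\alpha^h_tA\|\le
  CR^d\,\|A\|\sum_{m\ge R/(4n)}(Cn^d)^m/m!\,.
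$$
\end{enumerate}
\end{theorem}

For $A\in\cA_\infty$ we have Duhamel's formula
$$
  \alpha^{h'}_tA-\alpha^h_tA=\int_0^t\alpha^{h'}_s\,D_{h'-h}\,\alpha^h_{t-s}A\;ds .
$$
It shows that $\alpha^h_tA$ is continuous in $h$ for each $A\in\cA$, uniformly
for bounded $t$. The same computation shows that $\alpha^h$ is the only
automorphism group whose generator extends $D_h$.

We write $h\equiv h'$ if $h-h'$ is in the closed span in $\cA_\infty$ of the
elements $\tau_xA-A$. In this case $\alpha^h=\alpha^{h'}$ and
$\omega(h)=\omega(h')$ for $\omega\in\cT$. Let $\cG$ be the group generated by
the automorphisms $\alpha^v_t$ with $v$ finitely supported. It acts continuously
on $\cA_\infty$ and preserves the relation $\equiv$. By the uniqueness above,
\begin{equation}\label{conj}
  h\equiv\gamma(k),\;\;\gamma\in\cG\quad\Longrightarrow\quad
  \alpha^h_t=\gamma\,\alpha^k_t\,\gamma^{-1}.
\end{equation}

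\subsection{Ergodic states and entropy}
(See \cite{BR} and \cite{G}.)
For a cube $\Lambda$ we set $\ov A_\Lambda=|\Lambda|^{-1}\sum_{x\in\Lambda}\tau_xA$,
and for a state $\omega$ we set $|A|_\omega=\omega(A^*A)^{1/2}$. If $\omega$ is
ergodic, then
\begin{equation}\label{LLN}
  |\,\ov A_\Lambda-\omega(A)\,|_\omega\to0\quad\text{as }|\Lambda|\to\infty .
\end{equation}
For fixed $A$ and $\Lambda$, the triangle inequality gives, uniformly in
$\omega\in\cT$,
\begin{equation}\label{sub}
  |\,\ov A_{\Lambda'}|_\omega\le|\,\ov A_\Lambda|_\omega+o(1)
  \quad\text{as }|\Lambda'|\to\infty .
\end{equation}
There is no error term if $\Lambda'$ is tiled by translates of $\Lambda$.

The entropy $s$ is affine and upper semicontinuous on $\cT$, and
$s(\omega\circ\gamma)=s(\omega)$ for $\gamma\in\cG$ by \cite{LR1}. The states
with $\omega=\omega\circ\Delta$ are called diagonal, and we identify them with
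measures on $X$. We use two classical facts from \cite{G}. By the
Lanford--Ruelle theorem, an invariant measure that maximizes
$s(\mu)-\beta\mu(k)$ is a Gibbs measure for $\beta k$. By Dobrushin's theorem,
the Gibbs measure is unique if the maximal influences of the sites $z\ne0$ on the
conditional probability of $\xi_0=1$ have sum less than $1$.

A {\em pattern} on a cube $\Lambda$ is an element $a\in\{0,1\}^\Lambda$. Let
$\pi_a$ be the invariant measure on the orbit of its periodic extension.
For $f\in C(X)$ we have $\pi_a(f)-\ov f_\Lambda(\xi)\to0$ as $|\Lambda|\to\infty$,
uniformly in $a$ and in the configurations $\xi$ that extend $a$. The following
is the large deviation principle for the uniform Bernoulli measure \cite{FO,G}.

\begin{theorem}\label{LD}
Let $F$ be a closed and $O$ an open set of invariant measures on $X$. Then
$$
\begin{aligned}
  &\limsup_{|\Lambda|\to\infty}\,|\Lambda|^{-1}\log\#\{a:\pi_a\in F\}\le\sup_Fs,\\
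  &\liminf_{|\Lambda|\to\infty}\,|\Lambda|^{-1}\log\#\{a:\pi_a\in O\}\ge\sup_Os .
\end{aligned}
$$
\end{theorem}

\section{Proofs}

For large $|t|$ let $\Gamma_t=[m,2m)^d\cap\Z^d$, where
$m=\lfloor(\log|t|)^2/16\rfloor$. For a finitely supported $g:\Z^d\to\Z$ let
$J_g(z)=\sum_yg(y)J(z+y)$.

\subsection{Proof of Proposition \ref{Ising}}
Let the numbers $\zeta_z=\zeta_{-z}$ be independent and uniformly distributed in
$[1,2]$. We claim that almost surely, for every $g\ne0$,
\begin{equation}\label{equi}
  |\Gamma_t|^{-1}\sum_{z\in\Gamma_t}e^{itJ_g(z)}\to0\quad\text{as }|t|\to\infty .
\end{equation}
For large $|t|$ all the points $z+y$ involved lie in the positive orthant and
satisfy $e^{-\sqrt{|z+y|}}\ge|t|^{-1/2}$. Integrating over one variable, we see
that each term has expectation of modulus at most $2/(c_0|t|^{1/2})$. The terms
split into a bounded number of independent families. By Hoeffding's inequality,
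the average exceeds $\e$ in modulus with probability $O(e^{-c(\log|t|)^2})$,
where $c=c(g,\e)>0$. This is summable over $t\in\e\Z$. Each term is Lipschitz in
$t$ with a constant depending only on $g$, and changing $m$ by one changes the
average by $o(1)$. Hence \eqref{equi} follows from the Borel--Cantelli lemma.
For the rest of the paper we fix $k$ satisfying \eqref{equi}.

The next lemma says that no translation invariant state has macroscopic
coherence both at time $0$ and at a large time $t$. Its uniformity in the state
will be essential.

\begin{lemma}\label{dephasing}
If $\Delta A=\Delta B=0$, then
$\;\sup_{\omega\in\cT}|\,\omega(\ov B_{\Gamma_t}\,\alpha^k_tA)\,|\to0\;$ as
$|t|\to\infty$.
\end{lemma}

\begin{proof}
It suffices to consider matrix units $A=|a\rangle\langle a'|$ and
$B=|b\rangle\langle b'|$ on a cube $\Lambda$, with $p=a-a'\ne0$ and $q=b-b'\ne0$.
Up to a scalar of modulus one,
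$$
  \alpha^k_tA=A\,\exp\Big(it\sum_{y\notin\Lambda}\sum_{x\in\Lambda}
  p(x)J(y-x)\,\xi_y\Big).
$$
Let $g(y)=\sum_xp(x)q(x+y)$. Then $g\ne0$, since Laurent polynomials have no zero
divisors. If $z+\Lambda$ is disjoint from $\Lambda$, then
$$
  (\tau_zB)(\alpha^k_tA)=(\alpha^k_tA)\,B_z,\quad\text{where }
  B_z=e^{-itJ_g(z)}\,\tau_zB .
$$
So the quantity in the lemma is bounded by $\sup_\omega|Y|_\omega$, where $Y$ is
the average of $B_z$ over $\Gamma_t$. We apply van der Corput's argument. For a
fixed cube $\Lambda'$, replacing $B_z$ by
$|\Lambda'|^{-1}\sum_{y\in\Lambda'}B_{z+y}$ changes $Y$ by $o(1)$ in norm.
By convexity and translation invariance of $\omega$,
$$
  |Y|_\omega^2\le\frac1{|\Lambda'|^2}\sum_{y,y'\in\Lambda'}
  \Big|\,\frac1{|\Gamma_t|}\sum_{z\in\Gamma_t}
  e^{it(J_g(z+y)-J_g(z+y'))}\Big|+o(1).
$$
The terms with $y\ne y'$ tend to $0$ by \eqref{equi}, because distinct translates
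of $g$ are distinct. The other terms contribute $1/|\Lambda'|$, which is
arbitrarily small.
\end{proof}

Let $\Delta A=0$ and let $\omega$ be ergodic. Either $\omega(\alpha_t^kA)=0$ for
all $t$, or $\omega(B)\ne0$ for some $B=\alpha^k_sA$. In the second case
$\Delta B=0$, so Lemma \ref{dephasing} and \eqref{LLN} give
$\omega(B)\,\omega(\alpha^k_tA)\to0$. Thus $\omega(\alpha^k_tA)\to0$ in both
cases. This extends to all $\omega\in\cT$ by the ergodic decomposition and
dominated convergence. Since $\alpha^k_t$ fixes $C(X)$, the proposition follows.
\hfill$\square$

\subsection{Proof of Theorem \ref{main}}
The interaction $h$ will be the limit of interactions
$$
  h_j\equiv\gamma_j(k),\quad\text{where }\;\gamma_{j+1}=\gamma_j\circ\sigma_j
  \;\text{ and }\;\sigma_j\in\cG .
$$
We first describe the equilibrium states of $k$. Note that
$0\le k\le u_+=1+\frac12\sum_zJ(z)$. For $u\in[0,u_+]$ let
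$S(u)=\max\{s(\omega):\omega\in\cT,\ \omega(k)=u\}$. This function is concave and
upper semicontinuous, and hence continuous.

\begin{lemma}\label{equilibrium}
For each $u\in[0,u_+]$ the interaction $k$ has a unique equilibrium state $\mu_u$
of energy $u$. It is diagonal, ergodic, and continuous in $u$. For $0<u<u_+$ it is
a Gibbs measure with finite $\beta$. The function $S$ is strictly concave.
\end{lemma}

\begin{proof}
Passing from $\omega$ to $\omega\circ\Delta$ preserves the energy. It raises the
entropy in a finite set $\Lambda$ by a non-negative amount, which vanishes only if
$\omega_\Lambda$ is diagonal. This amount is superadditive in $\Lambda$, since
local channels do not increase mutual information. Hence
$s(\omega\circ\Delta)>s(\omega)$ unless $\omega$ is diagonal, and so all
equilibrium states are diagonal.

For an invariant measure $\mu$ we have
\begin{equation}\label{density}
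  \mu(\xi_0)\le\mu(k)\le\tfrac32\,\mu(\xi_0),\qquad
  \mu(1-\xi_0)\le u_+-\mu(k)\le\tfrac32\,\mu(1-\xi_0).
\end{equation}
Thus the only measures of energies $0$ and $u_+$ are the point masses at the two
constant configurations. In a Gibbs measure the conditional probability of
$\xi_0=1$ is $1/(1+e^{\beta m})$, where $m=1+\sum_zJ(z)\xi_z\in[1,3/2]$. Its
derivative in $m$ is at most $|\beta|e^{-|\beta|}<1$ in modulus, so Dobrushin's
condition holds for all $\beta$. Therefore the affine function
$s(\omega)-\beta\omega(k)$ has a unique maximizer, which must be ergodic. This
gives uniqueness and strict concavity. Continuity in $u$ follows from uniqueness
and upper semicontinuity of $s$.
\end{proof}

Let $\cC$ be the closure in $\cA_\infty$ of the set of interactions
$h\equiv\gamma(k)$, $\gamma\in\cG$. For $h\in\cC$ and $\omega\in\cT$ we have
$\omega(h)\in[0,u_+]$ and $s(\omega)\le S(\omega(h))$. We set
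$$
  \cE(h)=\{\,\nu\in\cT:\;s(\nu)=S(\nu(h))\,\}.
$$
The set of pairs $(h,\nu)$ with $\nu\in\cE(h)$ is closed. If $h\equiv\gamma(k)$,
then $\cE(h)$ consists of the states $\mu_u\circ\gamma^{-1}$. It follows that for
every $h\in\cC$ the set $\cE(h)$ contains states of all energies in $[0,u_+]$,
and so it is the set of equilibrium states of $h$.

\begin{lemma}\label{stability}
Let $h\equiv\gamma(k)$, $A\in\cA$, and $\e>0$. For all $h'\in\cC$ sufficiently
close to $h$,
\begin{enumerate}
\item $|\nu(A)-\mu_u(\gamma^{-1}A)|<\e\;$ for all $\nu\in\cE(h')$, where
$u=\nu(h')$;
\item $|\rho(A)-\rho(\gamma\Delta\gamma^{-1}A)|<\e\;$ for all
$\alpha^{h'}$-invariant $\rho\in\cT$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $h'\to h$. The limit points of states in $\cE(h')$ belong to $\cE(h)$. A limit
point $\rho$ of $\alpha^{h'}$-invariant states is $\alpha^h$-invariant, so
$\rho\circ\gamma$ is diagonal by \eqref{conj} and Proposition \ref{Ising}.
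Both claims now follow from compactness of $\cT$.
\end{proof}

\begin{lemma}\label{truncation}
Let $F$ be a compact set of ergodic states, let $B\ge0$ and $c,\e>0$, and suppose
that $\nu(B)<c$ on $F$. Then for some cube $\Lambda$ the positive part
$B'=(\ov B_\Lambda-c)_+$ satisfies $\nu(B')<\e$ on $F$. Moreover,
$\|B'\|\le\|B\|$ and
$$
  \omega(B)-c\le\omega(B')\le\omega(B)\quad\text{for all }\omega\in\cT .
$$
\end{lemma}

\begin{proof}
On $F$ we have $\nu(B')\le|\ov B_\Lambda-\nu(B)|_\nu$. Along the cubes of side
$2^m$ these continuous functions of $\nu$ decrease to $0$ by \eqref{LLN} and
\eqref{sub}. The convergence is uniform by Dini's theorem. The remaining claims
follow from $\ov B_\Lambda-c\le B'\le\ov B_\Lambda$.
\end{proof}

The following lemma provides the conjugacies. For $f\in C(X)$ we write
$\varphi_f(u)=\mu_u(f)$. Inequality (4) says that one step moves the expectation
of $Z$ toward its thermal value, up to an error controlled by a projection $\Pi$.

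\begin{lemma}\label{step}
Let $0<\theta\le1$ and $\e>0$. Let $\cZ\subset C(X)$ be a finite set of functions
with values in $[0,1]$, and let $G\in\cA$ satisfy $G\ge0$ and $\mu_u(G)<\e$ for all
$u$. Then for infinitely many $n$ there exist $\sigma\in\cG$, an interaction $y$,
a projection $\Pi\in\cA$, and a cube $Q'$ such that, as $n\to\infty$,
\begin{enumerate}
\item $\sigma(k)\equiv k+y$, and $y\to0$ in $\cA_\infty$;
\item $\limsup\|\sigma^{-1}A-A\|\le C\theta\|A\|\;$ for each $A\in\cA$;
\item $\|\Pi\,\ov G_{Q'}\Pi\|\le C\e$, and $\;\max_u\mu_u(\sigma^{-1}\Pi)\to0$;
\item for all $Z\in\cZ$ and $\omega\in\cT$, with $V=[0,n)^d$,
$$
\begin{aligned}
  \omega(\sigma\Delta\sigma^{-1}Z)\le\;&(1-2\theta^2)\,\omega(Z)
  +2\theta^2\,\omega\big(\varphi_Z(\ov k_V)\big)\\
  &+C\big(\theta^3+\theta\,\omega(\Pi)^{1/2}+\e\big).
\end{aligned}
$$
\end{enumerate}
\end{lemma}

\begin{proof}
Applying $\E_\varrho$ with $\varrho$ large, we may assume that $G$ and all
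$Z\in\cZ$ are supported in $\Lambda_\varrho$. Let
$\cF=\cZ\cup\{k,\,\xi_0,\,\Delta G\}$. We call an invariant measure $\mu$
{\em atypical} if $|\mu(f)-\varphi_f(\mu(k))|\ge\e$ for some $f\in\cF$.
Such measures form a compact set that contains no $\mu_u$. Hence there is
$\kappa>0$ such that every atypical $\mu$ satisfies
\begin{equation}\label{deficit}
  s(\mu)\le S(\mu(k))-5\kappa\quad\text{and}\quad
  5\kappa\le\mu(k)\le u_+-5\kappa .
\end{equation}
We choose a small $\delta>0$, then a large integer $L$, and then let $\ell$ tend to
infinity through the multiples of $4L$. We set
$$
  n=3\ell,\qquad N=n^d,\qquad r=\lceil n^{2/5}\rceil,\qquad V^+=[-r,n+r)^d .
$$
Let $\cN=\delta\Z\cap[4\kappa,u_+-4\kappa]$. A pattern $a$ on $V^+$ is called
atypical if $\pi_a$ is. To each such $a$ we assign $u(a)\in\cN$ with
$|\pi_a(k)-u(a)|\le\delta$. By \eqref{deficit}, continuity of $S$, and
Theorem \ref{LD},
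\begin{equation}\label{few}
  \#\{\,a\text{ atypical}:\;u(a)=u\,\}\le e^{N(S(u)-3\kappa)} .
\end{equation}

\vskip.1cm\noindent{\bf Marked tiles.}
Let $Q=[0,\ell)^d$, and call the cube $P=[\ell/2,\ell/2+L)^d$ its {\em marker}.
We prescribe the value $1$ on $P$, the value $0$ at the sites at distance one
from $P$, and the value $0$ on $(Q\cap L\Z^d)\setminus P$. The prescribed sites
form a fraction at most $2L^{-d}$ of $Q$. Let $u\in\cN$. We take the patterns
given by the lower bound in Theorem \ref{LD} for a small neighborhood of $\mu_u$,
and overwrite them at the prescribed sites. This yields at least
$e^{\ell^d(S(u)-\kappa/2)}$ patterns $b$ on $Q$ that have the prescribed values
and satisfy
\begin{equation}\label{tile}
  |\pi_b(f)-\mu_u(f)|<\delta/3\quad\text{for all }f\in\cF .
\end{equation}
We select a subset $\cM_u$ of them greedily, so that
\begin{equation}\label{code}
  \text{no two distinct patterns differ only within a translate of }\Lambda_\varrho .
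\end{equation}
This loses a factor polynomial in $\ell$, so $|\cM_u|\ge e^{\ell^d(S(u)-\kappa)}$.
By \eqref{tile} with $f=k$, the sets $\cM_u$ are disjoint and their union $\cM$
also satisfies \eqref{code}. By \eqref{density} and \eqref{tile}, each pattern in
$\cM$ has at least $2\kappa\ell^d$ ones and at least as many zeros.

A configuration has a {\em marked tile} at $x$ if its pattern on $x+Q$ is in $\cM$.
Every cube of side $L$ meets $L\Z^d$, and the marker is surrounded by zeros.
So in a marked tile, or in an array of marked tiles along $\ell\Z^d$, the only
cubes of side $L$ filled with ones are the markers. In particular, two marked tiles
of one configuration are at distance at least $\ell/4$ from each other, where
the distance is that of their positions.

The cube $V$ consists of $3^d$ translates of $Q$. A pattern on $V$ is a
{\em codeword} if it has marked tiles at the two corners $0$ and
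$(2\ell,\dots,2\ell)$, and its cubes of side $L$ filled with ones are exactly the
$3^d$ markers. Suppose that a configuration has codewords on $x+V$ and $x'+V$,
where $x\ne x'$. If $|x-x'|<\ell$, the central marker of the second lies in
$x+V$, which forces $x-x'\in\ell\Z^d$, a contradiction. Therefore
\begin{equation}\label{apart}
\begin{gathered}
  |x-x'|\ge\ell,\;\text{ and one of the two corner tiles of }x+V\\
  \text{is disjoint from }x'+V .
\end{gathered}
\end{equation}

\vskip.1cm\noindent{\bf Matching the energies.}
For a pattern $a$ on $V^+$ let
$H(a)=\sum_xa_x+\frac12\sum_{x\ne x'}J(x-x')a_xa_{x'}$, so that
$H(a)=N\pi_a(k)+o(N)$. We will construct an injective map $\iota$ on the atypical
patterns such that $\iota a$ is a codeword on $V$, agrees with $a$ outside $V$,
and satisfies
\begin{equation}\label{iota}
  |H(\iota a)-H(a)|\le e^{-\sqrt r/2},\qquad
  |\pi_{\iota a}(f)-\varphi_f(\pi_a(k))|\le\e\;\text{ for }f\in\cF .
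\end{equation}
Let $u=u(a)$. Fill $V$ with any $3^d$ tiles from $\cM_u$, keeping $a$ outside $V$.
We modify the resulting pattern $b$ in the central tile, in three steps.

First, we choose a cube $W$ of side $5r^2=o(\ell)$ away from the marker. We fill it
with zeros, except for ones at the endpoints of $r$ segments $[p_i,p_i+re_1]$.
The segments are placed at distance at least $r$ from each other and from the
complement of $W$. At this point $|H(b)-H(a)|\le2\delta N$.

Second, we flip unprescribed sites outside $W$, one at a time and all in the same
direction, until $0\le H(a)-H(b)<2$. Each flip changes $H$ by an amount between $1$
and $3/2$. So at most $2\delta N+1$ flips are needed, while at least $\kappa\ell^d$
sites are available for either direction.

Third, we expand the remainder $H(a)-H(b)$ greedily. As long as it is at least
$J(re_1)$, we subtract $J(me_1)$, where $m\ge1$ is the least integer for which this
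does not exceed the remainder. Since $J(me_1)\ge J((m-1)e_1)/6$ for $m\ge2$, each
subtraction removes either $J(e_1)$ or at least a sixth of the remainder. Thus the
process stops after $O(\sqrt r)$ steps, with integers $m_i\le r$. For each of them
we move the one at $p_i+re_1$ to $p_i+m_ie_1$. This raises $H$ by
$\sum_iJ(m_ie_1)+O\big(r\sum_{|z|\ge r}J(z)\big)$, which gives the first
inequality in \eqref{iota}.

The result is a codeword. Indeed, the prescribed values are intact outside $W$,
and the ones in $W$ form clusters of at most two sites. At most $3\delta N$ sites
were changed. For small $\delta$, this together with \eqref{tile} gives the second
inequality in \eqref{iota}. It also shows that each result comes from at most
$e^{\kappa N}$ fillings. So $a$ has at least $e^{N(S(u)-2\kappa)}$ admissible
images, and the images for different $u$ have different corner tiles.
By \eqref{few}, we can choose $\iota$ injective.

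\vskip.1cm\noindent{\bf The conjugacy.}
We define
$$
  w=\sum_{a\text{ atypical}}|\iota a\rangle\langle a|,\qquad
  v=N^{-1/2}(w+w^*),\qquad \sigma=\alpha^v_\theta .
$$
By \eqref{apart}, the partial isometries $\tau_xw$ with $x$ in a cube of side $\ell$
have orthogonal ranges. So any sum of distinct ones among them has norm at most
$N^{1/2}$. It follows that $\|\sum_{x\in Y}\tau_xv\|\le C$ for every
$Y\subset\Lambda_{20n}$. Hence for $A$ supported in $\Lambda_{2n}$,
\begin{equation}\label{Taylor}
  \|D_v^mA\|\le C\|A\|,\quad m=1,2,3 .
\end{equation}
In particular $\|\sigma^{\pm1}A-A\|\le C\theta\|A\|$, and (2) follows by
approximation.

Since $D_vk\equiv-D_kv$, we have $\sigma(k)\equiv k+y$ with
$y=-\int_0^\theta\alpha^v_s(D_kv)\,ds$. Up to a factor $i$, the map $D_k$
multiplies $|\iota a\rangle\langle a|$ by the difference of the two energies, which
is a function of the configuration outside $V^+$. This function differs from
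$H(\iota a)-H(a)$ by at most $N\sum_{|z|\ge r}J(z)$. Since $\iota$ is injective,
for large $n$ we obtain
$$
  \|D_kv\|\le\exp(-n^{1/5}/3),\qquad
  \|D_kv-\E_RD_kv\|\le e^{-\sqrt R/2}\;\text{ for }R\ge4n .
$$
For $R\le n^{2d+2}$ we have $R^\lambda\le n^{1/10}$, and we use
$\|y-\E_Ry\|\le2\|D_kv\|$. For $R>n^{2d+2}$ we apply Theorem \ref{LR}(2) to
$\E_{R/2}D_kv$ and get $\|y-\E_Ry\|\le e^{-\sqrt R/4}$. Thus $\|y\|_p\to0$ for every
$p$, which proves (1).

\vskip.1cm\noindent{\bf The projection.}
Let $\Pi$ be the indicator of the configurations that have a marked tile at some
$z\in[0,\ell/4)^d$. Such $z$ is unique. Let $Q'=[\ell/4+\varrho,\ell-\varrho)^d$,
so that $Q'+\Lambda_\varrho\subset z+Q$ and $|Q'|\ge2^{-d}|Q|$. Since
$\Delta G\ge0$, it follows from \eqref{tile} that the diagonal part of
$\Pi\,\ov G_{Q'}\Pi$ is at most $C\e$.

Suppose that $\Pi(\tau_xG)\Pi$, where $x\in Q'$, has a non-zero entry between
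configurations $\xi\ne\xi'$. They differ only in $x+\Lambda_\varrho$, so by
\eqref{code} their marked tiles are at different positions $z$ and $z'$. Then
$x+\Lambda_\varrho$ meets $z+P$, since otherwise the marked tile of $\xi'$ would
contain a second cube of ones. This leaves a number of choices for $x$ and $\xi'$
that is bounded independently of $\ell$. So the off-diagonal part of
$\Pi\,\ov G_{Q'}\Pi$ has absolute row and column sums $O(\ell^{-d})$, and its norm
tends to $0$. This proves the first part of (3).

For the second part, let $u_n\to u$. By (1) and Lemma \ref{stability}(1), the states
$\rho_n=\mu_{u_n}\circ\sigma^{-1}$ converge to $\mu_u$. If $u$ is an endpoint, then
$\rho_n(\Pi)\to0$, because counting ones and zeros in $[0,2\ell)^d$ gives
$$
  \rho_n(\Pi)\le C\kappa^{-1}\min\{\rho_n(\xi_0),\,1-\rho_n(\xi_0)\}.
$$
Otherwise, let $F_m$ be the indicator of the configurations that vanish on the
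intersection of $\Lambda_m$ with some coset of $L\Z^d$. For fixed $m$ and large $n$
we have $\Pi\le2\,\ov{(F_m)}_{Q'}$, so $\limsup\rho_n(\Pi)\le2\mu_u(F_m)$. This tends
to $0$ as $m\to\infty$, since the conditional probability of a one under $\mu_u$ is
bounded below. Thus (3) holds.

\vskip.1cm\noindent{\bf The inequality.}
Let $\iota_x\xi$ be obtained from $\xi$ by applying $\iota$ to the pattern on
$x+V^+$ if it is atypical, and let $\iota_x\xi=\xi$ otherwise. For $Z\in\cZ$ we set
$$
  \cL Z=N^{-1}{\sum}_x\,(Z\circ\iota_x-Z).
$$
For large $n$ this function is supported in $\Lambda_{2n}$ and bounded by $2$.
By translation invariance and \eqref{iota}, for all $\omega\in\cT$,
\begin{equation}\label{drift}
  \omega(\cL Z)=\omega(\ov Z_V\circ\iota_0)-\omega(Z)+o(1)
  \le\omega\big(\varphi_Z(\ov k_V)\big)-\omega(Z)+2\e .
\end{equation}

Let $M=\sum_{x\in\Lambda_{4n}}\tau_xv$. Then $D_vZ=i[M,Z]$ and
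$D_v^2Z=-[M,[M,Z]]$. Hence $\Delta D_vZ=0$ and
$$
  \tfrac12\,(\Delta D_v^2Z)(\xi)
  ={\sum}_{\xi'}\,|\langle\xi'|M|\xi\rangle|^2\,\big(Z(\xi')-Z(\xi)\big).
$$
We refer to $\tau_xw$ and $\tau_xw^*$ as the forward and backward {\em moves} at
$x\in\Lambda_{4n}$. The entry $\langle\xi'|M|\xi\rangle$ is $N^{-1/2}$ times the
number of moves that take $\xi$ to $\xi'$. This number is at most $C$ by
\eqref{apart}. We call $x\in\Lambda_{4n}$ {\em exceptional} for $\xi$ if one of the
two corner tiles of $x+V$ is marked in $\xi$. There are at most $C$ such positions,
and backward moves occur only at them. By \eqref{apart},
\begin{equation}\label{exceptional}
\begin{gathered}
  \text{if a forward move at }x'\text{ takes }\xi\text{ to a configuration with a}\\
  \text{codeword at }x\ne x',\text{ then }x\text{ is exceptional for }\xi .
\end{gathered}
\end{equation}
So all but at most $C$ of the configurations reached from $\xi$ are reached by
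exactly one move, and this move is forward. It follows that
$\|\frac12\Delta D_v^2Z-\cL Z\|\le C/N$. Taylor's formula and \eqref{Taylor} now give
$\Delta\sigma^{-1}Z=Z+\theta^2\cL Z+O(\theta^3+1/N)$, and then
\begin{equation}\label{expansion}
\begin{gathered}
  \sigma\Delta\sigma^{-1}Z=Z+2\theta^2\cL Z+Y+O(\theta^3+1/N),\\
  \text{where }\;Y=\theta D_vZ+\theta^2\big(\tfrac12D_v^2Z-\cL Z\big).
\end{gathered}
\end{equation}
The implied constants depend only on $d$.

Let $\Xi$ be the indicator of the configurations that have an exceptional position.
It is bounded by a sum of $C$ translates of $\Pi$. We claim that
$(1-\Xi)Y(1-\Xi)=0$. Let $\Xi(\xi)=\Xi(\xi')=0$. No single move joins $\xi$ to
$\xi'$, since every move starts or ends with a codeword. If two moves join them,
then the first is forward and the second is backward. By \eqref{exceptional} they
are at the same position, so $\xi'=\xi$. The diagonal entry of $\frac12D_v^2Z$ at
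such $\xi$ is exactly $\cL Z(\xi)$, and the claim follows. Since $\|Y\|\le C\theta$,
the Cauchy--Schwarz inequality yields $|\omega(Y)|\le C\theta\,\omega(\Pi)^{1/2}$.
Together with \eqref{drift} and \eqref{expansion}, this proves (4).
\end{proof}

\vskip.2cm
\begin{flushleft}
{\bf Construction of the interaction.}
\end{flushleft}

Let $\theta_j=(2j)^{-1/2}$ and $\e_j=4^{-j}$. Given $\gamma_j$ and
$h_j\equiv\gamma_j(k)$, we write
$$
  \Delta_j=\gamma_j\Delta\gamma_j^{-1},\qquad
  \nu^j_u=\mu_u\circ\gamma_j^{-1},\qquad
  A^{(j)}=\gamma_j^{-1}A-\Delta\gamma_j^{-1}A .
$$
A {\em test} is a triple $(A,I,c)$, where $0\le A\le1$, $I\subset\R$ is a closed
interval, and $c>0$. We say that $h_j$ {\em passes} it if $\nu^j_u(A)<c$ for all
$u\in I\cap[0,u_+]$. We fix a dense sequence $A_1,A_2,\dots$ in
$\{A\in\cA:0\le A\le1\}$. We also fix a list of tests in which every $(A_i,I,c)$ with
rational $c$ and rational endpoints of $I$ appears infinitely often.

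At stage $j$ we will have $\gamma_j$, $h_j$, a closed neighborhood $\cU_j$ of $h_j$
in $\cC$, and the following objects. The first is a finite set $\cP_j$ of tests
$(Z,I,\e_j)$ passed by $h_j$, with $Z=\Delta_jZ$. The second is an element
$G_j\ge0$ with $\nu^j_u(G_j)<\e_j$ for all $u$. The third is a time $T_j$, given by
Lemma \ref{dephasing}, such that
\begin{equation}\label{T}
  \big|\,\rho\big(\ov{(B^{(j)})}_{\Gamma_t}\,\alpha^k_tA^{(j)}\big)\big|\le\e_j
  \quad\text{for }|t|\ge T_j,\;\;\rho\in\cT,\;\;A,B\in\{A_1,\dots,A_j\}.
\end{equation}
We start with $\gamma_1=\mathrm{Id}$, $h_1=k$, $\cP_1=\emptyset$, and $G_1=0$.
We take $c_0$ in \eqref{k} and $\cU_1$ so small that $\cU_1$ lies in the given
neighborhood of $\xi_0$.

Suppose that stage $j$ is complete. Let $\cP_j^+$ consist of $\cP_j$ and, if $h_j$
passes it, the $j$-th test of the list. We apply Lemma \ref{step} with $\theta_j$,
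$\e_j$, $G=\gamma_j^{-1}G_j$, and the functions $\gamma_j^{-1}Z$ coming from $\cP_j$.
We set
$$
  \gamma_{j+1}=\gamma_j\sigma,\qquad h_{j+1}=h_j+\gamma_j(y),\qquad
  \Pi_j=\gamma_j(\Pi),\qquad V_j=V,
$$
so that $h_{j+1}\equiv\gamma_{j+1}(k)$. By Lemmas \ref{step} and \ref{stability}(1),
we can take $n\ge j$ so large that
\begin{equation}\label{choice}
\begin{aligned}
\text{(i)}\;\;\;&h_{j+1}\text{ is in the interior of }\cU_j
   \text{ and passes all tests in }\cP_j^+,\\
\text{(ii)}\;\;\;&\|A_i^{(j+1)}-A_i^{(j)}\|\le C\theta_j\;\text{ for }i\le j,\\
\text{(iii)}\;\;\;&\nu^{j+1}_u(G_j+\Pi_j)<2\e_j\;\text{ for all }u,\\
\text{(iv)}\;\;\;&\big\|\,\ov{(\gamma_j(k)-h_j)}_{V_j}\big\|\le\e_j .
\end{aligned}
\end{equation}

Let $(A,I,c)\in\cP_j^+$. Since $\nu_u^{j+1}\circ\Delta_{j+1}=\nu_u^{j+1}$, we can
apply Lemma \ref{truncation} to $\Delta_{j+1}A$. We obtain $A'=\Delta_{j+1}A'$ such
that $h_{j+1}$ passes the test $(A',I,\e_{j+1})$ and
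\begin{equation}\label{successor}
  \omega(\Delta_{j+1}A)-c\le\omega(A')\le\omega(\Delta_{j+1}A)
  \quad\text{for all }\omega\in\cT .
\end{equation}
We call this test the {\em successor} of $(A,I,c)$, and we let $\cP_{j+1}$ be the set
of all successors. Next, we apply Lemma \ref{truncation} to $\ov{(G_j)}_{Q'}+\Pi_j$
with $c=2\e_j$, which is possible by (iii), and obtain $G_{j+1}$. We choose
$T_{j+1}\ge T_j+1$ satisfying \eqref{T}. Finally, we take $\cU_{j+1}\subset\cU_j$ of
diameter at most $\e_j$ in a complete metric on $\cA_\infty$, and so small that for
all $h'\in\cU_{j+1}$,
\begin{equation}\label{nbhd}
\begin{aligned}
\text{(v)}\;\;\;&|\nu(A_i)-\nu^{j+1}_{\nu(h')}(A_i)|\le\e_j
   \;\text{ for }\nu\in\cE(h')\text{ and }i\le j,\\
\text{(vi)}\;\;\;&|\rho(A)-\rho(\Delta_{j+1}A)|\le\e_j
   \;\text{ for }(A,I,c)\in\cP_j^+\\
   &\text{and all }\alpha^{h'}\text{-invariant }\rho\in\cT,\\
\text{(vii)}\;\;\;&\|\alpha^{h'}_tA_i-\alpha^{h_{j+1}}_tA_i\|\le\e_j
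   \;\text{ for }|t|\le T_{j+1}\text{ and }i\le j .
\end{aligned}
\end{equation}
Here we used Lemma \ref{stability} and continuity of the dynamics. This completes
stage $j+1$.

The interactions $h_j$ converge to an interaction $h$ that lies in every $\cU_j$.
By (v), the only state in $\cE(h)$ of energy $u$ is $\nu_u=\lim_j\nu^j_u$, and the
convergence is uniform in $u$. This proves the first statement of the theorem.
The state $\nu_u$ is continuous in $u$. It is $\alpha^h$-invariant, being a limit of
$\alpha^{h_j}$-invariant states. It is also ergodic. Indeed, for $0<u<u_+$ it is the
unique maximizer of $s(\omega)-\beta\omega(h)$ for some $\beta$, by strict concavity
of $S$. At the endpoints $S(u)=0$, so $\nu_u$ is the only state in $\cT$ of that
extreme energy.

\vskip.2cm
\begin{flushleft}
{\bf Convergence of the diagonal parts.}
\end{flushleft}

From now on $\omega$ is an ergodic state and $u=\omega(h)$. First we show that the
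numbers $b_j=\omega(\Pi_j)$ are summable. For $B\ge0$ and a projection $\Pi$ we have
$$
  \|B+\Pi\|=\left\|\begin{pmatrix}B&B^{1/2}\Pi\\ \Pi B^{1/2}&\Pi\end{pmatrix}\right\|
  \le\max\{\|B\|,1\}+\|\Pi B\Pi\|^{1/2}.
$$
By Lemma \ref{step}(3), it follows that
$\|G_{j+1}\|\le\max\{\|G_j\|,1\}+C\e_j^{1/2}$, and so the norms $\|G_j\|$ are bounded.
On the other hand, $\omega(G_{j+1})\ge\omega(G_j)+b_j-2\e_j$ by
Lemma \ref{truncation}. Therefore
\begin{equation}\label{summable}
  {\sum}_j\,b_j<\infty .
\end{equation}

Now we prove that
\begin{equation}\label{diagonal}
  \omega\circ\Delta_j\to\nu_u\quad\text{as }j\to\infty .
\end{equation}
Let $A=A_i$ and let $c>\nu_u(A)$ be rational. If $I$ is a sufficiently short rational
interval with $u$ in its interior, then $h_j$ passes $(A,I,c)$ for all large $j$.
So this test belongs to $\cP^+_{j_0}$ for arbitrarily large $j_0$. We fix such $j_0$,
let $(Z_j,I,\e_j)$, $j>j_0$, be the consecutive successors of the test, and set
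$z_j=\omega(Z_j)$. By \eqref{successor} and Lemma \ref{step}(4), applied to the state
$\omega\circ\gamma_j$,
\begin{equation}\label{recursion}
  z_{j+1}\le\Big(1-\frac1j\Big)z_j+\frac{r_j}{j}
  +C\Big(j^{-3/2}+\sqrt{b_j/j}+\e_j\Big),
\end{equation}
where $r_j$ is $\e_j$ plus the probability that $\ov k_{V_j}\notin I$ in the state
$\omega\circ\gamma_j$. By (iv) and \eqref{LLN},
$$
  |\gamma_j(\ov k_{V_j})-u|_\omega\le\e_j+\|h_j-h\|+|\,\ov h_{V_j}-u|_\omega\to0,
$$
and hence $r_j\to0$. We multiply \eqref{recursion} by $j$ and sum up to $j=m$.
By \eqref{summable},
$$
  \sum_{j\le m}\sqrt{jb_j}\;\le\;\Big(m\sum_{j\le m}jb_j\Big)^{1/2}=o(m).
$$
Thus $mz_{m+1}=o(m)$, that is, $z_m\to0$.

The state $\rho_m=\omega\circ\Delta_m$ is $\alpha^{h_m}$-invariant, and
$h_m\in\cU_{j+1}$ for $j<m$. Applying (vi) and \eqref{successor} for
$j=j_0,\dots,m-1$, we obtain
$$
  \rho_m(A)\le c+2\sum_{j\ge j_0}\e_j+\rho_m(Z_m)=c+2\sum_{j\ge j_0}\e_j+z_m .
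$$
We let $m\to\infty$, then $j_0\to\infty$, and then $c\to\nu_u(A)$. This gives
$\limsup\rho_m(A)\le\nu_u(A)$. By density, the inequality holds for all $0\le A\le1$.
Applying it also to $1-A$, we obtain \eqref{diagonal}.

\vskip.2cm
\begin{flushleft}
{\bf Convergence in time.}
\end{flushleft}

If $\omega=\nu_u$, there is nothing to prove, since this state is stationary.
Otherwise we choose $B$ among the $A_i$ with $\omega(B)\ne\nu_u(B)$. Let $A$ be any of
the $A_i$. For large $|t|$ we define $j=j(t)$ by $T_j\le|t|<T_{j+1}$, and we set
$$
  Y_t=\alpha_t^{h_{j+1}}A-\Delta_{j+1}A=\gamma_{j+1}\big(\alpha^k_tA^{(j+1)}\big).
$$
By (vii) and \eqref{diagonal},
\begin{equation}\label{reduction}
  \omega(\alpha^h_tA)=\nu_u(A)+\omega(Y_t)+o(1)\quad\text{as }|t|\to\infty .
\end{equation}
We apply \eqref{T} to the state $\omega\circ\gamma_{j+1}$, and we use (ii) to replace
$A^{(j)}$ and $B^{(j)}$ by $A^{(j+1)}$ and $B^{(j+1)}$. This yields
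\begin{equation}\label{last}
  \big|\,\omega\big((\ov B_{\Gamma_t}-\Delta_{j+1}\ov B_{\Gamma_t})\,Y_t\big)\big|
  \le\e_j+C\theta_j\to0 .
\end{equation}

Each of the two terms in the parentheses is close to a constant. For the first one,
$|\ov B_{\Gamma_t}-\omega(B)|_\omega\to0$ by \eqref{LLN}. For the second one, the
Schwarz inequality for $\Delta_{j+1}$ and \eqref{sub} give, for any fixed cube
$\Lambda$,
$$
  |\Delta_{j+1}\ov B_{\Gamma_t}-\nu_u(B)|_\omega
  \le|\ov B_{\Gamma_t}-\nu_u(B)|_{\rho_{j+1}}
  \le|\ov B_\Lambda-\nu_u(B)|_{\rho_{j+1}}+o(1).
$$
By \eqref{diagonal}, the right side tends to $|\ov B_\Lambda-\nu_u(B)|_{\nu_u}$, which
is arbitrarily small for large $\Lambda$ since $\nu_u$ is ergodic. Thus \eqref{last}
implies that
$$
  \big(\omega(B)-\nu_u(B)\big)\,\omega(Y_t)\to0,
$$
and so $\omega(Y_t)\to0$. By \eqref{reduction}, $\omega(\alpha^h_tA)\to\nu_u(A)$.
The span of the $A_i$ is dense in $\cA$, and the second statement of the theorem
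follows.
\hfill$\square$

\end{document}
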